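# Gaussian-optimal dimension reduction in $O(n\log n)$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gaussian matrix with $O(\varepsilon^{-2}w(X)^2)$ rows embeds any subset $X$ of the unit sphere of $\mathbb R^n$ with distortion $\varepsilon$, where $w$ is the Gaussian width. Known fast transforms either need extra logarithmic factors in the number of rows or apply only to restricted classes of sets. We prove that $O(n\log n)$ random plane rotations (Kac's walk), followed by a coordinate projection, match the Gaussian guarantee up to a constant factor for every set and every target dimension $m$. A variant runs in time $O(n\log m)$. This gives fast Johnson–Lindenstrauss transforms and restricted isometries with the optimal number of rows in all parameter ranges. It also gives fast manifold embedding and recovery with the Gaussian number of measurements.

## 1. Introduction

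For a bounded set $X\subset\mathbb R^n$, put $w(X)=\mathbb E\sup_{x\in X}|\langle g,x\rangle|$, where $g$ is a standard Gaussian vector, and $\operatorname{rad}X=\sup_{x\in X}\|x\|$. Let $\Phi$ be an $m\times n$ matrix with independent $N(0,1/m)$ entries. Then, with probability at least $1-2e^{-u^2}$,

$$\sup_{x\in X}\big|\|\Phi x\|-\|x\|\big|\le C\,\frac{w(X)+u\operatorname{rad}X}{\sqrt m}. \tag{1}$$

This is Gordon's theorem [Go] in the form given in [Sc, LMPV]. It contains the Johnson–Lindenstrauss (JL) lemma and the restricted isometry property (RIP). Up to constants, it also contains the manifold embedding theorem of Eftekhari and Wakin [EW].

Applying a Gaussian matrix costs $mn$ operations. Since the work of Ailon and Chazelle [AC], a central question has been whether the same guarantee can be had in time $O(n\log n)$; see [Ai].

### Previous results

**Optimal dimension in a restricted range.** Consider $N$ points and fixed $\varepsilon$. Dimension $O(\varepsilon^{-2}\log N)$ was reached in time $O(n\log n)$ for $\log N$ up to about $n^{1/3}$ in [AC], and up to about $n^{1/2}$ in [AL1, BK]. Optimal fast RIP matrices were known for sparsity up to about $n^{1/2}$ [AR].

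Ailon and Chazelle conjectured that $O(n\log n+\mathrm{poly}(\log N,1/\varepsilon))$ steps of Kac's walk suffice. Jain, Pillai, Sah, Sawhney and Smith [JPSSS] confirmed this with a two-stage algorithm running in time

$$O\big(n\log n+\min\{n\log N,\ \varepsilon^{-2}\log^2N\,(\log\log N)^2\log^3n\}\big).$$

This is again $O(n\log n)$ only below the square-root barrier. The same barrier appears in Chiclana's recent work [Ch]. For a single run of the walk, Pillai, Smith and Vaikuntanathan [PSV] show that $O(n\log^3n)$ steps suffice for polynomially many points and fixed $\varepsilon$.

**The full range, with extra rows.** Subsampled Fourier and Hadamard matrices work in all ranges but lose logarithmic factors [RV, AL2, KW, HR]. For RIP of order $s$ at fixed distortion, Burstein, Iosevich and Krause [BIK] obtain $O(s\log(en/s)\log 2s)$ rows. The last factor is necessary for subsampled Hadamard matrices [BLLMR].

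**General sets.** Oymak, Recht and Soltanolkotabi [ORS] need $O(\varepsilon^{-2}w^2\log^4n)$ rows. Sun and Xu [SX] recently obtained $O(\varepsilon^{-2}w^2\log^4(e+w/\varepsilon))$. They ask whether Hadamard-based embeddings can reach $O(\varepsilon^{-2}w^2)$. The fast manifold embeddings of [YWR, IST] also lose logarithmic factors. For the special case of subspaces, fast embeddings of optimal dimension were already known [CDDR].

### New results

Call a random $m\times n$ matrix $\Phi$ **$K$-optimal** if

$$\big\|\,\|\Phi x\|^2-1\big\|_{L^p}\le K\Big(\sqrt{\frac pm}+\frac pm\Big)\qquad\text{for all unit }x\text{ and all }p\ge1. \tag{2}$$

These are the moment bounds of a Gaussian matrix. They imply (1), with $C$ depending only on $K$ (Lemma 10).

*Kac's walk* is $Q_T=R_T\cdots R_1$. The $R_t$ are independent, and each rotates a uniformly chosen pair of coordinates by a uniform angle. Let $P_m$ denote restriction to the first $m$ coordinates.

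**Theorem 1.** For every $A\ge1$ there is $C=C(A)$ with the following property. Let $n\ge2$ and $T\ge Cn\log n$. Then there is a random orthogonal matrix $U$, within total variation distance $n^{-A}$ of $Q_T$, such that $\sqrt{n/m}\,P_mU$ is $C$-optimal for every $1\le m\le n$.

Consequently, for every $m\le n$, every bounded $X$ and every $u\ge0$, the matrix $\Phi=\sqrt{n/m}\,P_mQ_T$ satisfies (1) with probability at least $1-2e^{-u^2}-n^{-A}$.

The order $n\log n$ is sharp. If $T\le\frac14n\log n$, then with probability tending to one some coordinate $i$ is never touched, and then $\|\Phi e_i\|\in\{0,\sqrt{n/m}\}$. A given coordinate is untouched with probability $(1-2/n)^T$. So a polynomially small exceptional probability is also unavoidable when $T=O(n\log n)$.

**Theorem 2.** There is an absolute constant $K$ such that, for all $2\le m\le n$, there is a $K$-optimal random $m\times n$ matrix $\Phi$ for which $\Phi$ and $\Phi^{\mathsf T}$ can be applied in $O(n\log m)$ arithmetic operations.

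This matrix is built from independent random signs and one fixed $m\times m$ matrix $W$. A run of Kac's walk with $O(m\log m)$ steps is a valid choice of $W$ with probability at least $1-m^{-10}$.

**Theorem 3.** For every $A\ge1$ there is $C=C(A)$ with the following property. Let $n\ge4$ be a power of two, let $H$ be the orthogonal Walsh–Hadamard matrix, and let $r\ge C(\log\log n)^2$. Let $D_1,\dots,D_r$ be independent random diagonal sign matrices, and let $P_\Omega$ restrict to an independent uniform set of $m$ coordinates. Then, for every bounded $X$ and $u\ge0$,

$$\Phi=\sqrt{n/m}\,P_\Omega HD_r\cdots HD_1$$

satisfies (1) with probability at least $1-2e^{-u^2}-n^{-A}$.

This answers Question I of [SX], using a slowly growing number of Hadamard blocks.

By standard width estimates, each of these matrices has distortion $\varepsilon$ with the numbers of rows below. The only restriction is $m\le n$.

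| Set | Rows |
|---|---|
| $N$ points | $O(\varepsilon^{-2}\log N)$ |
| $s$-sparse vectors in any fixed orthonormal basis | $O(\varepsilon^{-2}s\log(en/s))$ |
| $n_1\times n_2$ matrices of rank at most $\rho$ | $O(\varepsilon^{-2}\rho(n_1+n_2))$ |
| any $X\subset S^{n-1}$ | $O(\varepsilon^{-2}w(X)^2)$ |

For a single vector, Theorem 2 gives failure probability $\eta$ with $O(\min\{n,\varepsilon^{-2}\log(1/\eta)\})$ rows, for every $\eta\le1/2$. This matches the lower bound for arbitrary distributions of matrices [JW, KMN].

For the problems studied in [EW] we obtain the following.

**Corollary 4.** Let $\mathcal M\subset\mathbb R^n$ be a compact $d$-dimensional submanifold without boundary, with reach $\tau$ and volume $V$. As in [EW], assume $V/\tau^d\ge(21/\sqrt d)^d$. Fix $x\in\mathbb R^n$, $0<\varepsilon\le1/3$ and $0<\eta<1$. Let $\Phi$ be the matrix of Theorem 2, with

$$m\ge C\varepsilon^{-2}\big(d+\log(d^{d/2}V/\tau^d)+\log(2/\eta)\big).$$

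With probability at least $1-\eta$, both of the following hold.

1. $\Phi$ preserves all distances between points of $\mathcal M$ within a factor $1\pm\varepsilon$.
2. For every $e\in\mathbb R^m$, every minimizer $\hat x$ of $\|\Phi x+e-\Phi z\|$ over $z\in\mathcal M$ satisfies

$$\|x-\hat x\|\le(1+3\varepsilon)\operatorname{dist}(x,\mathcal M)+(2+3\varepsilon)\|e\|.$$

Thus the guarantees of [EW] hold for a matrix applied in time $O(n\log m)$, and without the additive error $\varepsilon\tau/40$ of [EW, Theorem 4].

Our constants are very large, and we have not tried to optimize them.

### The idea

The main step is an uncertainty principle at all scales: every $k\times k$ submatrix of $Q_T$ has norm $O((k/n)^{1/30})$. Known chaining bounds give this for $k\le n/\log^{10}n$. A direct union bound cannot cover larger $k$, because a single vector can fail to spread with polynomially small probability.

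A weaker event does have overwhelming probability. At some moment in a short time window, the vector has *few* large coordinates, although these may carry much of its mass. We use this fact once forward and once backward in time. This bounds the submatrices of size $\ell$ in terms of the submatrices of size $\ell/\Lambda$ of slightly shorter walks, where $\Lambda$ is a large constant. The extra times add up over the scales, and their sum is $O(n\log n)$.

This argument occupies Sections 3 and 4. Sections 5 and 6 turn the uncertainty principle into (2). There we use the splitting of a vector into a sparse part and a flat part from [AL2, KW], and the use of $\ell_4$ norms from [AL1].

## 2. Preliminaries

Throughout, $\|\cdot\|$ is the Euclidean norm, and $C$ denotes a constant that may change from line to line. A *random sign matrix* is diagonal, with independent uniform $\pm1$ entries.

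For real $0<\alpha\le n$, let $\Sigma_\alpha$ be the set of vectors of norm at most one with at most $\alpha$ nonzero coordinates. Define

$$\|v\|_{(\alpha)}=\sup_{y\in\Sigma_\alpha}\langle y,v\rangle,\qquad \theta_W(\alpha,\beta)=\sup_{x\in\Sigma_\alpha,\ y\in\Sigma_\beta}\langle y,Wx\rangle .$$

Thus $\|v\|_{(\alpha)}$ is the norm of the $\lfloor\alpha\rfloor$ largest coordinates of $v$. Call $W\in O(n)$ **$B$-spreading** if

$$\theta_W(k,k)\le B(k/n)^{1/30}\qquad\text{for all }0<k\le n.$$

This property is unchanged by transposition and by multiplication with sign matrices.

For $\alpha\ge1$, take $\frac12$-nets of the unit spheres of all coordinate subspaces of dimension $\lfloor\alpha\rfloor$. This gives a set $\mathcal N_\alpha\subset\Sigma_\alpha$ of unit vectors with

$$\log|\mathcal N_\alpha|\le3\alpha\log\frac{en}{\alpha},\qquad \|v\|_{(\alpha)}\le2\max_{y\in\mathcal N_\alpha}\langle y,v\rangle,\qquad \theta_W(\alpha,\beta)\le4\max_{x\in\mathcal N_\alpha,\,y\in\mathcal N_\beta}\langle y,Wx\rangle. \tag{3}$$

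For $\|x\|\le1$, let the *head* $h_k(x)$ keep the coordinates with $x_i^2\ge2/k$ and set the others to zero. Let $f_k(x)=x-h_k(x)$ be the *flat part*. Then $h_k(x)\in\Sigma_k$ and $\|f_k(x)\|_\infty^2\le2/k$. For a random sign matrix $D$ and a fixed unit vector $y$, Hoeffding's inequality gives

$$\mathbb P\big(|\langle y,Df_k(x)\rangle|>2\sqrt{p/k}\,\big)\le2e^{-p}. \tag{4}$$

We quote four results. Below, $\xi_1,\dots,\xi_n$ are independent uniform signs.

**(T1) Convex concentration** [BLM, Theorem 6.10]. If $F$ is convex and $L$-Lipschitz on $\mathbb R^n$, then $\mathbb P(F(\xi)>\mathbb EF(\xi)+t)\le e^{-t^2/(8L^2)}$.

**(T2) The Rudelson–Vershynin lemma** [RV; FR, Lemma 12.36]. If $a_1,\dots,a_n\in\mathbb R^{2n}$ satisfy $\|a_i\|_\infty\le\mu$, and $1\le s\le n$, then

$$\mathbb E\sup_z\Big|\sum_i\xi_i\langle a_i,z\rangle^2\Big|\le C\mu\sqrt s\,\log^2(2n)\,\sup_z\Big(\sum_i\langle a_i,z\rangle^2\Big)^{1/2}.$$

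Both suprema are over $s$-sparse vectors of norm at most one.

**(T3) Two facts about Kac's walk** [JPSSS, Lemmas 3.3 and 2.4, arXiv numbering]. For each $A$ there is $C_A$ such that the following hold for $n\ge10$ and $T\ge C_An\log n$.

- (a) With probability at least $1-n^{-A}$, all entries of $Q_T$ have absolute value at most $C_A\sqrt{\log n/n}$.
- (b) $Q_T$ is within total variation distance $n^{-A}$ of $\Pi Q_TE$. Here $\Pi$ is a uniform signed permutation matrix of determinant one, $E$ is a uniform sign matrix of determinant one, and the three factors are independent.

**(T4) Talagrand's comparison theorem** [Ve, §§8.5–8.6]. Suppose $Z_0=0$ and $\|Z_x-Z_y\|_{L^p}\le L\sqrt p\,\|x-y\|$ for all $x,y\in\mathbb R^n$ and $p\ge1$. Then $\sup_{x\in X}|Z_x|\le CL(w(X)+u\operatorname{rad}X)$ with probability at least $1-2e^{-u^2}$.

### The signed walk

We treat two cases together. In the *Kac case*, the $R_t$ are the steps of Kac's walk. In the *Hadamard case*, $R_t=H$. Let $D_t,D_t'$ be independent random sign matrices, and put

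$$G_t=D_t'R_tD_t,\qquad W_{a,b}=G_bG_{b-1}\cdots G_{a+1},\qquad W_{a,a}=I.$$

The $G_t$ are i.i.d., and $G_t^{\mathsf T}$ has the same law as $G_t$.

In the Kac case the signs are only a device for the proof. Conjugating $R_t$ by a fixed sign matrix can only reverse its angle, so it preserves the law of $R_t$. Conditioning on the signs and moving them all to the left therefore gives, for $T\ge1$,

$$W_{0,T}\overset{d}{=}DQ_T, \tag{5}$$

where $D$ is a random sign matrix independent of $Q_T$.

## 3. An escape lemma

Fix $\Lambda=2^{270}$, so that $\Lambda^{1/30}=512$. To a density $\delta\in(0,1)$ we attach the parameters

$$\ell=\delta n,\qquad s=\ell/\Lambda,\qquad k=\delta^{9/10}n,\qquad p=8\ell\log(e/\delta), \tag{6}$$

and the window length

$$J(\delta)=\begin{cases}\lceil144\Lambda n\delta^{-1/10}\rceil&\text{in the Kac case},\\ 1+\lceil16\Lambda\log(e/\delta)\rceil&\text{in the Hadamard case}.\end{cases}$$

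Choose an absolute constant $\delta_0\in(0,1)$ so small that, for all $\delta\le\delta_0$,

$$p\le k\le n/8,\qquad 192k^2/n\le s/2. \tag{7}$$

**Lemma 5.** Let $\Lambda/n\le\delta\le\delta_0$ and $J=J(\delta)$. Let $x$ be a unit vector and $x_t=W_{0,t}x$. With probability at least $1-2e^{-p}$,

$$\min_{0\le t<J}\|h_k(x_t)\|\le4\max_{0\le t<J}\|x_t\|_{(s)}+2(k/n)^{1/4}.$$

*Proof in the Kac case.* Let $\nu_t$ be the number of nonzero coordinates of $h_k(x_t)$. It suffices to show that $\nu_t\le s$ for some $t<J$, since then $\|h_k(x_t)\|\le\|x_t\|_{(s)}$.

Let $u_i=k\,x_t(i)^2$, so that $\sum_iu_i=k$ and $\nu_t=\#\{i:u_i\ge2\}$. Put $\varphi(u)=\min(u,1)$ and consider the potential

$$S_t=\sum_i\varphi(u_i)\in[0,k],\qquad \Delta_t=S_{t+1}-S_t.$$

One step chooses a uniform pair $\{i,j\}$. It replaces $(u_i,u_j)$ by $(\rho\cos^2\psi,\rho\sin^2\psi)$, where $\rho=u_i+u_j$ and $\psi$ is uniform. Before and after the step, the pair contributes between $\min(\rho,1)$ and $\min(\rho,2)$ to the potential. Hence $|\Delta_t|\le1$, and $\Delta_t=0$ if $\rho\le1$. Write $\Delta_t^\pm$ for the positive and negative parts, and $\mathbb E_t$ for expectation given the first $t$ steps.

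*Losses.* If $\rho>1$, the pair contributes at least $1$ after the step, and $\max(\varphi(u_i),\varphi(u_j))>\frac12$. So in all cases

$$\Delta_t^-\le2\varphi(u_i)\varphi(u_j),\qquad\text{and hence}\qquad \mathbb E_t\Delta_t^-\le\frac{2k^2}{n(n-1)}\le\frac{4k^2}{n^2}.$$

*Gains.* At most $4k\le n/2$ indices have $u_j>\frac14$. So with probability at least $\nu_t/n$, the chosen pair has $u_i\ge2$ and $u_j\le\frac14$. Such a pair contributes at most $\frac54$. With probability $\frac13$ we have $\cos^2\psi\in[\frac14,\frac34]$, and then it contributes at least $\frac32$ after the step. Thus

$$\mathbb E_t\Delta_t^+\ge\frac{\nu_t}{12n}.$$

*Concentration.* For a random variable $Y\in[0,1]$, convexity gives $\mathbb Ee^{Y}\le e^{2\mathbb EY}$ and $\mathbb Ee^{-Y}\le e^{-\mathbb EY/2}$. Apply these conditionally at each step and use Markov's inequality. With probability at least $1-2e^{-p}$,

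$$\sum_{t<J}\Delta_t^-\le\frac{8Jk^2}{n^2}+p,\qquad \sum_{t<J}\Delta_t^+\ge\frac1{24n}\sum_{t<J}\nu_t-p.$$

Since $\sum_{t<J}\Delta_t\le k$, it follows from (7) and the choice of $J$ that

$$\frac1J\sum_{t<J}\nu_t\le\frac{24n(k+2p)}{J}+\frac{192k^2}{n}\le\frac s2+\frac s2=s.\qquad\square$$

*Proof in the Hadamard case.* Condition on the first $t$ steps. Put $\eta=\|x_t\|_{(s)}$, and let $v$ be $x_t$ with its $\lfloor s\rfloor$ largest coordinates set to zero. Then $\|v\|_\infty\le\eta/\sqrt{\lfloor s\rfloor}$.

As a function of the signs, $F=\|HD_{t+1}v\|_{(k)}$ is convex and $\|v\|_\infty$-Lipschitz. By Hölder's inequality and the fourth-moment bound for sums of random signs,

$$\mathbb EF\le k^{1/4}\big(\mathbb E\|HD_{t+1}v\|_4^4\big)^{1/4}\le(3k/n)^{1/4}.$$

Apply (T1) with deviation $3\eta$. With conditional probability at least $1-e^{-s/2}$,

$$\|h_k(x_{t+1})\|\le\|x_{t+1}\|_{(k)}\le\eta+F\le4\|x_t\|_{(s)}+2(k/n)^{1/4}.$$

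The probability that this fails for every $t=0,\dots,J-2$ is at most $e^{-(J-1)s/2}\le e^{-p}$. $\square$

## 4. The uncertainty principle at all scales

**Proposition 6.** For every $A\ge1$ there are constants $B,C$ and a time $T_*=T_*(n)\ge1$ such that $W_{0,T_*}$ is $B$-spreading with probability at least $1-n^{-A}$. In the Kac case $T_*\le Cn\log n$. In the Hadamard case $T_*\le C(\log\log n)^2$.

*Proof.* Every orthogonal matrix is $n^{1/30}$-spreading, so we may assume that $n$ is large in terms of $A$. We control all long time intervals at once. For $1\le T\le n^2$, define the random variable

$$\Theta(\alpha,\beta;T)=\max\{\theta_{W_{a,b}}(\alpha,\beta):\ 0\le a<b\le n^2,\ b-a\ge T\}.$$

It is nondecreasing in $\alpha$ and $\beta$, and nonincreasing in $T$.

**Step 1: small densities.** There are $t_0$ and $\mu=C_A\sqrt{\log n/n}$ such that, for each $t\ge t_0$, all entries of $W_{0,t}$ are bounded by $\mu$ with probability at least $1-n^{-A-5}$. In the Kac case we take $t_0=O_A(n\log n)$, by (T3a) and (5). In the Hadamard case we take $t_0=1$, by Hoeffding's inequality applied to the signs $D_t$.

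Suppose $b-a\ge2t_0$, and put $c=a+t_0$. Write

$$W_{a,b}=V'D_{c+1}V,\qquad V=W_{a,c},\qquad V'=W_{c+1,b}D'_{c+1}R_{c+1}.$$

The three factors are independent, and $V'$ equals $W_{c,b}$ up to column signs. Condition on $V$ and $V'$, and suppose that their entries are bounded by $\mu$.

Let $\xi$ be the diagonal of $D_{c+1}$. Put $a_i=(V^{\mathsf T}e_i,V'e_i)\in\mathbb R^{2n}$ and $z_\pm=(x,\pm y)/\sqrt2$. Then

$$\langle y,W_{a,b}x\rangle=\sum_i\xi_i(Vx)_i(V'^{\mathsf T}y)_i=\frac12\sum_i\xi_i\big(\langle a_i,z_+\rangle^2-\langle a_i,z_-\rangle^2\big).$$

Also $\sum_i\langle a_i,z\rangle^2\le2\|z\|^2$ for all $z$. So for an integer $1\le q\le n/2$, (T2) gives

$$\mathbb E_\xi\,\theta_{W_{a,b}}(q,q)\le C\mu\sqrt q\log^2n.$$

As a function of $\xi$, $\theta_{W_{a,b}}(q,q)$ is convex. Its Lipschitz constant is at most $\sup_{x\in\Sigma_q}\|Vx\|_\infty\le\mu\sqrt q$. By (T1), it is at most $C_A\sqrt{q/n}\,\log^{5/2}n$, except with probability $\exp(-\frac18\log^4n)$.

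Take a union bound over $a,b,q$. With probability $1-O(n^{-A-1})$,

$$\Theta(\delta n,\delta n;2t_0)\le C_A\delta^{1/4}\qquad\text{for all }\delta\le\log^{-10}n. \tag{8}$$

**Step 2: from one scale to the next.** Fix $\log^{-10}n\le\delta\le\delta_0$, and use the parameters (6) and $J=J(\delta)$. We claim that, except with probability $O(n^6e^{-2\ell})$,

$$\Theta(\alpha,\ell;T+J)\le16\,\Theta(\alpha,s;T)+C\delta^{1/30} \tag{9}$$

for both $\alpha\in\{s,\ell\}$ and all $1\le T\le n^2-J$.

Fix $a,b$ with $b-a\ge J$, and fix $x\in\mathcal N_\alpha$ and $y\in\mathcal N_\ell$. Put $x_t=W_{a,t}x$. For each $t$ in the window $b-J\le t<b$,

$$\langle y,W_{a,b}x\rangle\le\|h_k(x_t)\|+|\langle y,W_{t,b}f_k(x_t)\rangle|. \tag{10}$$

The last inner product has the form $\langle y',D_{t+1}f_k(x_t)\rangle$, where $y'$ is a unit vector and the pair $(y',x_t)$ is independent of $D_{t+1}$. By (4), its absolute value is at most $2\sqrt{p/k}$ for all $t$ in the window simultaneously, except with probability $2Je^{-p}$.

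Next apply Lemma 5 to the window, conditionally on $x_{b-J}$. In (10), choose the time $t$ that minimizes $\|h_k(x_t)\|$. Except with total probability $(2J+2)e^{-p}$, we get

$$\langle y,W_{a,b}x\rangle\le4\max_{b-J\le t<b}\|W_{a,t}x\|_{(s)}+2(k/n)^{1/4}+2\sqrt{p/k}. \tag{11}$$

The last two terms equal $2\delta^{9/40}+2(8\delta^{1/10}\log(e/\delta))^{1/2}$, which is at most $C\delta^{1/30}$.

There are at most $n^4$ pairs $(a,b)$. By (3), for each $\alpha$ there are at most $e^{6\ell\log(e/\delta)}$ pairs $(x,y)$. Since $p=8\ell\log(e/\delta)$ and $J\le n^2$, the bound (11) holds for all these choices except with probability $O(n^6e^{-2\ell})$.

If $b-a\ge T+J$, every $t$ in the window has $t-a\ge T$. So the maximum in (11) is at most $\Theta(\alpha,s;T)$. The last inequality in (3) now proves (9).

Now reverse time. The sequence $(G_{n^2+1-t}^{\mathsf T})_{1\le t\le n^2}$ has the same law as $(G_t)_{1\le t\le n^2}$, and passing to it exchanges the first two arguments of $\Theta$. Apply (9) with $\alpha=s$ to this sequence. With the same exceptional probability,

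$$\Theta(\ell,s;T+J)\le16\,\Theta(s,s;T)+C\delta^{1/30}.$$

Combining this with (9) for $\alpha=\ell$ gives, for all $1\le T\le n^2-2J$,

$$\Theta(\ell,\ell;T+2J)\le256\,\Theta(s,s;T)+C\delta^{1/30}. \tag{12}$$

**Step 3: iteration.** Let $\delta_j=\delta_0\Lambda^{-j}$, and let $j_*$ be the first index with $\delta_{j_*}<\log^{-10}n$. Then $j_*=O(\log\log n)$. Define

$$T_{j_*}=2t_0,\qquad T_j=T_{j+1}+2J(\delta_j)\quad(0\le j<j_*),\qquad T_*=T_0.$$

In the Kac case, the numbers $\delta_j^{-1/10}$ with $j<j_*$ form a geometric progression bounded by $\log n$. Hence $T_*=O_A(n\log n)$. In the Hadamard case each $J(\delta_j)$ is $O(\log\log n)$, so $T_*=O((\log\log n)^2)$. In both cases $T_*\le n^2$ for large $n$.

For large $n$, with probability at least $1-n^{-A}$, (8) holds and (12) holds at every $\delta_j$ with $j<j_*$. On this event put

$$\kappa_j=\delta_j^{-1/30}\,\Theta(\delta_jn,\delta_jn;T_j).$$

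Then $\kappa_{j_*}\le C_A$ by (8). By (12),

$$\kappa_j\le256\Lambda^{-1/30}\kappa_{j+1}+C=\tfrac12\kappa_{j+1}+C.$$

So all the $\kappa_j$ are bounded in terms of $A$ alone.

This gives the spreading inequality for $W_{0,T_*}$ at the densities $\delta_j$. Monotonicity extends it to the densities between them, at the cost of a factor $\Lambda^{1/30}$. Densities below $\delta_{j_*}$ are covered by (8), and those above $\delta_0$ by $\theta\le1$. $\square$

## 5. From spreading to subgaussian rotations

Call a random matrix $U\in O(n)$ **$K$-subgaussian** if $\|\langle y,Ux\rangle\|_{L^p}\le K\sqrt{p/n}$ for all unit $x,y$ and all $p\ge1$. This property is preserved under multiplication, on either side, by an independent random orthogonal matrix.

**Proposition 7.** Let $W_1,\dots,W_{120}$ be fixed $B$-spreading matrices, and let $D_0,\dots,D_{120}$ be independent random sign matrices. Then

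$$U=D_{120}W_{120}D_{119}\cdots D_1W_1D_0$$

is $K$-subgaussian, with $K$ depending only on $B$.

*Proof.* Constants may depend on $B$. Fix unit vectors $x,y$, and put

$$u=W_{60}D_{59}\cdots W_1D_0x,\qquad v=W_{61}^{\mathsf T}D_{61}\cdots W_{120}^{\mathsf T}D_{120}y.$$

Then $\langle y,Ux\rangle=\langle v,D_{60}u\rangle$, and $(u,v)$ is independent of $D_{60}$.

We first show that, for each integer $1\le\ell\le n$,

$$\mathbb P\big(\|u\|_{(\ell)}>C(\ell/n)^{1/3}\big)\le Ce^{-\ell}. \tag{13}$$

Put $\delta=\ell/n$ and, in this proof, $k=\delta^{1/6}n$. Define $x_0=x$ and $x_j=W_jD_{j-1}h_k(x_{j-1})$. Heads are $k$-sparse, so the spreading property gives

$$\|h_k(x_j)\|\le B\delta^{1/180}\|h_k(x_{j-1})\|,\qquad\text{hence}\qquad\|h_k(x_{60})\|\le B^{60}\delta^{1/3}.$$

Splitting off the flat part at each stage, we have

$$D_{60}u=D_{60}h_k(x_{60})+\sum_{j=0}^{60}(D_{60}W_{60}\cdots D_{j+1}W_{j+1})\,D_jf_k(x_j).$$

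In the $j$th summand, $D_j$ is independent of $x_j$ and of the matrix in parentheses, jointly. Apply (4) with $p=4\ell\log(e/\delta)$, and take a union bound over $\mathcal N_\ell$. Except with probability $2e^{-\ell}$, that summand has $\|\cdot\|_{(\ell)}$-norm at most

$$4\sqrt{p/k}=8\big(\delta^{5/6}\log(e/\delta)\big)^{1/2}\le C\delta^{1/3}.$$

This proves (13). The same bound holds for $v$.

Now fix an integer $1\le q\le n$. Except with probability $Ce^{-q}$, both $\|u\|_{(\ell)}$ and $\|v\|_{(\ell)}$ are at most $C(\ell/n)^{1/3}$ for all integers $q\le\ell\le n$. Condition on such $u$ and $v$. Let $S$ consist of the positions of the $q$ largest coordinates of $u$ and the $q$ largest coordinates of $v$. Then

$$\sum_{i\in S}|u_iv_i|\le2\|u\|_{(q)}\|v\|_{(q)}\le C(q/n)^{2/3}\le C\sqrt{q/n}.$$

The $\ell$th largest absolute value of a coordinate of $u$ is at most $\|u\|_{(\ell)}/\sqrt\ell$. Therefore

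$$\sum_{i\notin S}u_i^4\le Cn^{-4/3}\sum_{\ell=1}^n\ell^{-2/3}\le\frac Cn.$$

The same holds for $v$, so $\sum_{i\notin S}u_i^2v_i^2\le C/n$. Hoeffding's inequality for $D_{60}$ now yields

$$\mathbb P\big(|\langle y,Ux\rangle|>C\sqrt{q/n}\,\big)\le Ce^{-q}.$$

For $q>n$ this is trivial, since $|\langle y,Ux\rangle|\le1$. Integrating the tail proves the proposition. $\square$

## 6. From subgaussian rotations to embeddings

The first lemma uses a standard pairing symmetrization, which also appears in [SX].

**Lemma 8.** Let $U\in O(n)$ be $K$-subgaussian, and let $\Omega$ be an independent uniform set of $m$ coordinates. Then $\sqrt{n/m}\,P_\Omega U$ is $CK^2$-optimal.

*Proof.* It suffices to treat integer $p$. Fix a unit vector $x$. Put $z=\sqrt n\,Ux$ and $Y_\Omega=\sum_{i\in\Omega}z_i^2$. Let $\Omega'$ be an independent copy of $\Omega$. Since $\mathbb E_{\Omega'}Y_{\Omega'}=m$, Jensen's inequality gives $\|Y_\Omega-m\|_{L^p}\le\|Y_\Omega-Y_{\Omega'}\|_{L^p}$.

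Match $\Omega\setminus\Omega'$ with $\Omega'\setminus\Omega$ uniformly at random. Exchanging the two ends of any of the matched pairs preserves the joint law. Hence, with independent signs $\xi_i$,

$$\|Y_\Omega-m\|_{L^p}\le2\max_{|I|\le m}\Big\|\sum_{i\in I}\xi_iz_i^2\Big\|_{L^p}. \tag{14}$$

By Jensen's inequality we may take $|I|=m$. Let $z_1^*\ge\dots\ge z_m^*$ be the absolute values of the coordinates of $z_I$. Apply (3) in $\mathbb R^I$, and bound the maximum of $q$th powers by their sum. This gives

$$\big\|\,\|z_I\|_{(j)}\big\|_{L^q}\le2eK\sqrt q\qquad\text{whenever }q\ge3j\log(em/j). \tag{15}$$

If $p\ge m$, take $j=m$ and $q=4p$. Then the right side of (14) is at most $CK^2p$.

Suppose $p<m$. Khintchine's inequality, applied conditionally on $z$, gives

$$\Big\|\sum_{i\in I}\xi_iz_i^2\Big\|_{L^p}\le\big\|\,\|z_I\|_{(p)}\big\|_{L^{2p}}^2+\sqrt p\,\Big(\sum_{j>p}\|z_j^*\|_{L^{4p}}^4\Big)^{1/2}.$$

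Use (15) with $q=4j\log(em/j)$, which is at least $4p$ for $j\ge p$. The first term is at most $CK^2p\log(em/p)\le CK^2\sqrt{pm}$. Since $z_j^*\le\|z_I\|_{(j)}/\sqrt j$, the second is at most

$$CK^2\sqrt p\,\Big(\sum_{j\le m}\log^2(em/j)\Big)^{1/2}\le CK^2\sqrt{pm}.$$

Dividing (14) by $m$ gives (2). $\square$

**Lemma 9.** Let $U_1,\dots,U_b\in O(m)$ be independent and $K$-subgaussian, with $-U_i\overset d=U_i$. Then the $m\times bm$ matrix $\Phi=[U_1\ \cdots\ U_b]$ is $CK^2$-optimal.

*Proof.* Split a unit vector $x$ into blocks $x_1,\dots,x_b\in\mathbb R^m$, and put $v_i=U_ix_i$. Since $\|v_i\|=\|x_i\|$,

$$\|\Phi x\|^2-1=\sum_{i\ne j}\langle v_i,v_j\rangle=4\,\mathbb E_I\Big\langle\sum_{i\in I}v_i,\sum_{j\notin I}v_j\Big\rangle,$$

where $I$ is a uniform subset of $\{1,\dots,b\}$.

Fix $I$, and call the two sums $v$ and $v'$. They are independent. The $v_i$ are independent, symmetric and subgaussian, so $\mathbb Ee^{\langle v,y\rangle}\le e^{\sigma^2\|y\|^2/2}$ for all $y$, with $\sigma^2=CK^2/m$. The same holds for $v'$. Let $g$ be an independent standard Gaussian vector in $\mathbb R^m$. For $|\lambda|\sigma^2\le\frac12$,

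$$\mathbb Ee^{\lambda\langle v,v'\rangle}\le\mathbb Ee^{\lambda^2\sigma^2\|v'\|^2/2}=\mathbb Ee^{\lambda\sigma\langle g,v'\rangle}\le\mathbb Ee^{\lambda^2\sigma^4\|g\|^2/2}=(1-\lambda^2\sigma^4)^{-m/2}\le e^{m\lambda^2\sigma^4}.$$

This Bernstein-type bound gives $\|\langle v,v'\rangle\|_{L^p}\le C\sigma^2(\sqrt{pm}+p)$. Averaging over $I$ proves (2). $\square$

The last lemma follows the method of [Sc, LMPV]. We include the proof to show that it needs nothing beyond (2).

**Lemma 10.** A $K$-optimal matrix satisfies (1) with probability at least $1-2e^{-u^2}$, with $C$ depending only on $K$.

*Proof.* Put $Z_x=\|\Phi x\|-\|x\|$. By (T4), it suffices to prove

$$\|Z_x-Z_y\|_{L^p}\le C\sqrt{p/m}\,\|x-y\|. \tag{16}$$

For $y=0$ this follows from (2), homogeneity, and the inequality $|t-1|\le\min(|t^2-1|,|t^2-1|^{1/2})$ for $t\ge0$.

Next let $x,y$ be unit vectors. Then

$$|Z_x-Z_y|\le\|\Phi(x-y)\|\le\|x-y\|+|Z_{x-y}|.$$

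This proves (16) when $p\ge m$. For $p\le m$, put $\Gamma(v,v')=\langle\Phi v,\Phi v'\rangle-\langle v,v'\rangle$. Polarizing (2) gives $\|\Gamma(v,v')\|_{L^p}\le2K\sqrt{p/m}\,\|v\|\|v'\|$. We have the identity

$$\Gamma(x-y,x+y)=(Z_x-Z_y)(2+Z_x+Z_y),$$

and therefore

$$2|Z_x-Z_y|\le|\Gamma(x-y,x+y)|+\|\Phi(x-y)\|\,(|Z_x|+|Z_y|).$$

Take $L^p$ norms. For the last product, use Cauchy–Schwarz and the case $y=0$ with exponent $2p$. This proves (16) for unit vectors, and hence whenever $\|x\|=\|y\|$.

Finally, let $0<\|x\|\le\|y\|$ and $y'=y\|x\|/\|y\|$. Then $Z_y-Z_{y'}=Z_{y-y'}$, $\|y-y'\|\le\|x-y\|$ and $\|x-y'\|\le2\|x-y\|$. The cases already proved give (16). $\square$

## 7. Proofs of the main results

**Theorems 1 and 3.** For bounded $n$, both statements hold for every orthogonal matrix once $C$ is large. So assume that $n$ is large.

Take $T_*$ and $B$ from Proposition 6, with exponent $A+1$, and let $T\ge120T_*$. Split the signed walk into independent segments:

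$$W_{0,T}=W'W_{120}\cdots W_1,$$

where each $W_i$ has length $T_*$. The law of each $W_i$ is invariant under multiplication by sign matrices on either side. So inserting independent random sign matrices before and after each $W_i$ does not change the law of the product.

Let $U_0$ be this product with each $W_i$ conditioned to be $B$-spreading. Its total variation distance from $W_{0,T}$ is at most $120n^{-A-1}$. By Proposition 7, applied conditionally on the segments, $U_0$ is $K$-subgaussian with $K=K(A)$.

In the Hadamard case, $W_{0,T}$ has the law of $HD_T\cdots HD_1$ multiplied on the left by a random sign matrix. That factor does not affect the norm of any coordinate projection. Lemmas 8 and 10, applied to $U_0$, prove Theorem 3.

In the Kac case, both $U_0$ and $W_{0,T}$ have determinant one with probability exactly $\frac12$. Condition both on this event, and call the resulting version of $U_0$ by the name $U_1$. Then $U_1$ is $2K$-subgaussian. By (5), it is within total variation distance $240n^{-A-1}$ of $EQ_T$, with $E$ as in (T3b).

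Put $U=\Pi U_1$, with $\Pi$ independent and as in (T3b). The law of $Q_T$ is invariant under conjugation by sign matrices, so $\Pi EQ_T\overset d=\Pi Q_TE$. By (T3b) with exponent $A+1$, and enlarging $C$ if needed, $U$ is within total variation distance $241n^{-A-1}\le n^{-A}$ of $Q_T$.

Up to signs and order, the first $m$ rows of $U$ are a uniform, independently chosen set of $m$ rows of $U_1$. Lemmas 8 and 10 prove Theorem 1. $\square$

**Theorem 2.** Apply Proposition 6 and (5) in dimension $m$, with $A=10$. A run of Kac's walk with $O(m\log m)$ steps is $B$-spreading with probability at least $1-m^{-10}$. Fix one such matrix $W$.

Let $U_1,\dots,U_{\lceil n/m\rceil}$ be independent copies of $D_{120}WD_{119}\cdots WD_0$. Let $\Phi$ consist of the first $n$ columns of $[U_1\ \cdots\ U_{\lceil n/m\rceil}]$. By Proposition 7 and Lemma 9, $\Phi$ is $K$-optimal for an absolute constant $K$. Each block and its transpose cost $O(m\log m)$ operations, so the total cost is $O(n\log m)$. $\square$

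**Corollary 4.** Let $X_0$ be the set of unit secants of $\mathcal M$. By [EW, Lemma 15], for each $0<\rho\le\frac12$ it is covered by at most

$$2\big(6.12\sqrt d/\rho^2\big)^{2d}(V/\tau^d)^2$$

balls of radius $\rho$. Dudley's entropy bound then gives $w(X_0)^2\le C(d+\log(d^{d/2}V/\tau^d))$.

Let $x^*$ be a point of $\mathcal M$ nearest to $x$, and put $X_1=\{(z-x)/\|z-x\|:z\in\mathcal M,\ z\ne x\}$. For $z\in\mathcal M$,

$$z-x=(z-x^*)+(x^*-x),\qquad\|x^*-x\|\le\|z-x\|,\qquad\|z-x^*\|\le2\|z-x\|.$$

Hence $w(X_1)\le2w(X_0)+1$. By Theorem 2 and Lemma 10, with probability at least $1-\eta$ the matrix $\Phi$ has distortion at most $\varepsilon$ on $X_0\cup X_1$. This proves the first statement. On the same event, the minimality of $\hat x$ gives

$$(1-\varepsilon)\|x-\hat x\|\le\|\Phi(x-\hat x)\|\le\|\Phi(x-x^*)\|+2\|e\|\le(1+\varepsilon)\|x-x^*\|+2\|e\|.$$

Divide by $1-\varepsilon$ and use $\varepsilon\le\frac13$. $\square$

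## References

[AC] N. Ailon, B. Chazelle. The fast Johnson–Lindenstrauss transform and approximate nearest neighbors. *SIAM J. Comput.* 39 (2009).

[Ai] N. Ailon. Fast Johnson–Lindenstrauss: history, recent progress and open questions. Talk abstract, Theory Day, Open University of Israel, 2013.

[AL1] N. Ailon, E. Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. *Discrete Comput. Geom.* 42 (2009).

[AL2] N. Ailon, E. Liberty. An almost optimal unrestricted fast Johnson–Lindenstrauss transform. *ACM Trans. Algorithms* 9 (2013).

[AR] N. Ailon, H. Rauhut. Fast and RIP-optimal transforms. *Discrete Comput. Geom.* 52 (2014).

[BIK] W. Burstein, A. Iosevich, B. Krause. Fourier ratio and restricted isometry via entropic descent. arXiv:2609.22568.

[BK] S. Bamberger, F. Krahmer. Optimal fast Johnson–Lindenstrauss embeddings for large data sets. *Sampl. Theory Signal Process. Data Anal.* 19 (2021).

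[BLLMR] J. Błasiok, P. Lopatto, K. Luh, J. Marcinek, S. Rao. An improved lower bound for sparse reconstruction from subsampled Hadamard matrices. *FOCS* 2019.

[BLM] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

[CDDR] S. Chenakkod, M. Dereziński, X. Dong, M. Rudelson. Optimal embedding dimension for sparse subspace embeddings. *STOC* 2024.

[Ch] R. Chiclana. Randomly permuted orthogonal products and fast dimension reduction. arXiv:2608.18557.

[EW] A. Eftekhari, M. B. Wakin. New analysis of manifold embeddings and signal recovery from compressive measurements. arXiv:1306.4748.

[FR] S. Foucart, H. Rauhut. *A Mathematical Introduction to Compressive Sensing*. Birkhäuser, 2013.

[Go] Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$. *Geometric Aspects of Functional Analysis*, 1988.

[HR] I. Haviv, O. Regev. The restricted isometry property of subsampled Fourier matrices. *SODA* 2016.

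[IST] M. Iwen, B. Schmidt, A. Tavakoli. On fast Johnson–Lindenstrauss embeddings of compact submanifolds of $\mathbb R^N$ with boundary. arXiv:2110.04193.

[JPSSS] V. Jain, N. Pillai, A. Sah, M. Sawhney, A. Smith. Fast and memory-optimal dimension reduction using Kac's walk. *Ann. Appl. Probab.* 32 (2022); arXiv:2003.10069.

[JW] T. S. Jayram, D. Woodruff. Optimal bounds for Johnson–Lindenstrauss transforms and streaming problems with subconstant error. *ACM Trans. Algorithms* 9 (2013).

[KMN] D. Kane, R. Meka, J. Nelson. Almost optimal explicit Johnson–Lindenstrauss families. *RANDOM* 2011.

[KW] F. Krahmer, R. Ward. New and improved Johnson–Lindenstrauss embeddings via the restricted isometry property. *SIAM J. Math. Anal.* 43 (2011).

[LMPV] C. Liaw, A. Mehrabian, Y. Plan, R. Vershynin. A simple tool for bounding the deviation of random matrices on geometric sets. *Geometric Aspects of Functional Analysis*, 2017.

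[ORS] S. Oymak, B. Recht, M. Soltanolkotabi. Isometric sketching of any set via the restricted isometry property. arXiv:1506.03521.

[PSV] N. Pillai, A. Smith, V. Vaikuntanathan. On the pseudo-mixing of Kac's walk. arXiv:2608.17374.

[RV] M. Rudelson, R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. *Comm. Pure Appl. Math.* 61 (2008).

[Sc] G. Schechtman. Two observations regarding embedding subsets of Euclidean spaces in normed spaces. *Adv. Math.* 200 (2006).

[SX] M. Sun, Z. Xu. Hadamard transforms for dimension reduction. arXiv:2610.25762.

[Ve] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

[YWR] H. L. Yap, M. B. Wakin, C. J. Rozell. Stable manifold embeddings with structured random matrices. arXiv:1209.3312.
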